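\documentclass{article}
\usepackage{times}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\opt}{\operatorname{opt}}

\title{An Algorithm for Streaming K-Median and K-Means in $O(k)$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The memory needed to cluster a stream in a general metric space does not grow with the length of the stream.
We give a one-pass algorithm that keeps $O(k)$ words and, with probability $0.99$, returns at most $k$ centers whose $k$-median or $k$-means cost is within a constant factor of optimal.
The best previous bound was $O(k\log n)$ words for a stream of $n$ points.
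With $k\cdot\mathrm{poly}(1/\eps)$ words and probability $0.9$, the factor becomes $2+\eps$ for $k$-median and $4+\eps$ for $k$-means.
The dependence on $k$ is optimal, and no algorithm that stores $o(n)$ points beats these factors.
\end{abstract}

\section{Introduction}

In metric clustering the input is a sequence $V$ of $n$ points in a metric space with distance $d$.
One looks for a set $C$ of at most $k$ centers that minimizes
\[
\cost(V,C)=\sum_{v\in V}d(v,C)^z ,\qquad d(v,C)=\min_{c\in C}d(v,c).
\]
The exponent $z=1$ gives $k$-median and $z=2$ gives $k$-means.
We treat any constant $z\ge1$, and $O(\cdot)$ hides factors that depend only on $z$.
The optimal cost, with centers anywhere in the space, is denoted by $W^*$.

A streaming algorithm reads $V$ once, in an arbitrary order that is fixed in advance.
We use the usual model for general metrics.
The algorithm can obtain the distance between any two points that it currently stores, and a discarded point can be neither queried nor output.
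A word holds one point or one number.
The numbers that our algorithms keep are counters, distances, thresholds and random draws.

Two limits apply to every such algorithm.
First, it must store $k$ points, since the stream may have exactly $k$ distinct points.
Second, it cannot beat the factor $2^z$ in sublinear space, as the following standard example shows (compare \cite{BLLR21}).
Let $N=\lfloor\eps n/4^{z+1}\rfloor>k$ and pick $c$ uniformly among the first $N$ points.
All distances are $2$, except that $c$ is at distance $1$ from each of the last $n-N$ points.
Then $W^*\le n+2^zN$, and a solution without $c$ costs at least $2^z(n-k-1)>(2^z-\eps)W^*$.
The first $N$ points reveal nothing about $c$.
To achieve the factor $2^z-\eps$ with probability $1/2$, an algorithm must therefore be able to store $N/2=\Omega(\eps n)$ points.

We show that both limits can be reached at once.
Algorithm~\ref{algStream} uses $O(k)$ words and $O(k)$ distance evaluations per item that it processes, and gives a solution of cost $O(W^*)$ (Theorem~\ref{thmConstant}).
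Section~\ref{secOptimal} improves the cost to $(2^z+\eps)W^*$ with
\[
O\left(k\,\eps^{-2z-2}\log(1/\eps)\right)
\]
words (Theorem~\ref{thmMain}).
The memory bounds hold in the worst case, and nothing about $n$, $W^*$ or the aspect ratio has to be known.
The failure probability can be reduced to $\delta$ at the price of a factor $O(\log(1/\delta))$ in memory.
The factor $2^z+\eps$ uses a final search that takes time $(1/\eps)^{O(k)}$.
If an offline $\alpha$-approximation replaces the search, the factor is $(2^z+\eps)\alpha$.

\subsection{Motivation}

For $k$-center, the doubling algorithm of Charikar et al.\ \cite{CCFM97} has given a constant factor with $O(k)$ stored points since 1997.
It is natural to ask whether the sum objectives can also be approximated in space proportional to the output.
Cohen-Addad et al.\ \cite{CWWZ25} ask more broadly whether streaming has an inherent space overhead for clustering, and they remove the dependence on $n$ for Euclidean inputs.
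Their method maintains a coreset, a weighted set that preserves the cost of every solution.
In general metrics, coresets of fixed accuracy need $\Omega(k\log n)$ points even offline \cite{BBHJKW20}.
The other known route, online facility location, has an $\Omega(\log n/\log\log n)$ lower bound on its competitive ratio \cite{Fotakis08}.
Both methods thus lose a factor that grows with $n$, and it was not clear whether the problem itself requires this loss.

\subsection{Prior Art}

Guha et al.\ \cite{GMMMO03} obtained a constant factor for streaming $k$-median in space $n^{\eps}$.
Charikar, O'Callaghan and Panigrahy \cite{COP03} reduced the space to $O(k\log^2n)$.
They run Meyerson's online facility location algorithm \cite{Meyerson01} in phases of growing facility cost, and feed the weighted centers of each phase to the next.
Braverman et al.\ \cite{BMORST11} brought this to $O(k\log n)$; see also \cite{SWM11}.
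Braverman, Lang, Levin and Rudoy \cite{BLLR21} keep $O(\eps^{-3}k\log n)$ weighted centers of cost $(2+\eps)W^*$, from which they extract $k$ medians with factor $17.66+\eps$.
Streaming coresets \cite{BFLR19} are more accurate but are subject to the lower bound above.
To our knowledge, $O(k\log n)$ was the best bound for any constant factor in general metrics, even with constant success probability.
Some of these algorithms fail with probability only $1/\mathrm{poly}(n)$; at that confidence our bound is also $O(k\log n)$.
In $\mathbb R^D$, where centers need not be input points, \cite{CWZ23,CWWZ25} achieve the factor $1+\eps$.
The latter uses $\tilde O(Dk\,\mathrm{poly}(1/\eps))$ words.

Our starting point is the online $k$-means algorithm of Liberty, Sriharsha and Sviridenko \cite{LSS14}, which builds on \cite{Meyerson01}.
It opens a center at a point with probability equal to the point's service cost divided by a facility cost $f$, and it raises $f$ when too many centers have been opened.
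Its key lemma says that a region pays at most $f$ in expectation while it waits for its first center.
Applying the lemma to $\log n$ rings around each optimal center gives $k\log n$.
We keep the sampling rate, the rule for raising $f$, the initialization and the waiting lemma.
We add a rule for merging centers, and show that the waiting cost then has to be paid in full for only $O(k)$ regions.

Fotakis \cite{Fotakis11} already closed facilities by means of replacement radii, in a one-pass constant-factor algorithm for facility location.
That guarantee concerns the distance from each point to the nearest surviving facility.
To come down to $k$ centers one also needs accurate \emph{weights}, although the points that make up a weight are gone by the time better centers appear.
Theorem~\ref{thmCost} controls this error and is our main technical step.
Our radii are randomized relatives of those of Mettu and Plaxton \cite{MP03}, and our phases follow \cite{COP03}.
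Section~\ref{secOptimal} uses three further known ideas: sampling the difference between a point and its center \cite{FL11}, sampling probabilities that decrease over time \cite{BFLR19}, and replacing a cheap prefix of the stream by a coarse summary \cite{Guha09,BLLR21}.

\section{Algorithm with a Known Facility Cost}\label{secKnown}

Suppose first that a facility cost $f>0$ is given; the intended value is about $W^*/k$.
The input is a fixed sequence $X$ of \emph{items}.
An item $x$ is a point with a weight $w(x)>0$, and several items may share a location.
We write $\cost(X,C)=\sum_xw(x)d(x,C)^z$, and $\opt_K(X)$ for the optimal cost with $K$ centers.

The idea is to draw, for each item, the distance beyond which it would open a center.
This is its \emph{radius}.
A small radius is evidence of a heavy region, so a center gives way when an item of smaller radius opens within its own radius.
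Radii are powers of two, which makes the successive moves of an item form a geometric series.

\begin{algorithm}[h]
\begin{algorithmic}
\STATE {\bf input:} $X$, $f$
\STATE $S\gets\emptyset$
\FOR{$x\in X$}
\STATE draw $u_x$ from the exponential distribution of rate $w(x)$
\STATE $\rho(x)\gets\min\{2^j: j\in\mathbb Z,\ 2^j\ge(fu_x)^{1/z}\}$
\STATE $A\gets\{y\in S:\rho(y)\le\rho(x)\text{ and }d(x,y)\le\rho(x)\}$
\IF{$A\ne\emptyset$}
\STATE assign $x$ to the nearest $y\in A$; \ $\mu(y)\gets\mu(y)+w(x)$
\ELSE
\STATE $\mu(x)\gets w(x)$
\FOR{$y\in S$ with $d(x,y)\le\rho(y)$}
\STATE merge $y$ into $x$: \ $\mu(x)\gets\mu(x)+\mu(y)$; \ $S\gets S\setminus\{y\}$
\ENDFOR
\STATE $S\gets S\cup\{x\}$; assign $x$ to itself
\ENDIF
\ENDFOR
\end{algorithmic}
\caption{Weighted centers for a known facility cost}\label{algKnown}
\end{algorithm}

Only the centers $S$, their radii $\rho$ and their weights $\mu$ are stored.
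Let $S_t$ be the set of centers after $t$ items.
When $y$ is merged into $x$, we regard all items of $y$ as reassigned to $x$.
For an item $x$ that has arrived by time $t$, let $\pi_t(x)\in S_t$ be its center, and put
\[
b_t(x)=d(x,\pi_t(x))+2\rho(\pi_t(x)),\qquad T_t=\sum_xw(x)\,d(x,\pi_t(x))^z .
\]
Sums at time $t$ range over the first $t$ items.
We will often use that $fu_x\le\rho(x)^z<2^zfu_x$.

\begin{lemma}\label{lemBasic}
The following hold for every outcome of the radii.
\begin{enumerate}
\item[(a)] Distinct $y,y'\in S_t$ satisfy $d(y,y')>\max\{\rho(y),\rho(y')\}$.
\item[(b)] We have $\rho(\pi_t(x))\le\rho(x)$ and $b_t(x)\le3\rho(x)$, and $b_t(x)$ is nonincreasing in $t$.
\item[(c)] If $y\in S_t$ and $q$ has arrived by time $t$, then $\rho(y)\le d(y,q)+3\rho(q)$.
\item[(d)] If $q$ arrives no later than $x$, then $b_t(x)\le5d(x,q)+15\rho(q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
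(a) Suppose that $x$ becomes a center and $y$ survives.
Then $d(x,y)>\rho(y)$.
If $\rho(y)\le\rho(x)$, then also $d(x,y)>\rho(x)$, because $A=\emptyset$.

(b) Both bounds hold when $x$ arrives.
If a center $y$ is merged into a new center $y'$, then $d(y,y')\le\rho(y)$.
Since $A$ was empty, $\rho(y')<\rho(y)$, and so $\rho(y')\le\rho(y)/2$.
Hence $d(y,y')+2\rho(y')\le2\rho(y)$.

(c) If $y=\pi_t(q)$, use (b).
Otherwise (a) and (b) give $\rho(y)<d(y,\pi_t(q))\le d(y,q)+3\rho(q)$.

(d) By (b) we may take $t$ to be the arrival time of $x$.
Let $y=\pi_t(x)$, $q'=\pi_t(q)$ and $h=d(x,q)+3\rho(q)$.
By (b), $d(x,q')+2\rho(q')\le h$, which settles the case $y=q'$.
Otherwise we claim that $d(x,y)\le h$.
This is clear if $y=x$.
If $y\neq x$, then $S$ did not change in this step.
Either $q'\in A$ and $d(x,y)\le d(x,q')$, or $q'\notin A$ and $d(x,y)\le\rho(x)<\max\{\rho(q'),d(x,q')\}$.
This proves the claim.
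By (a), $\rho(y)<d(y,q')\le2h$, so $b_t(x)\le5h$.
\end{proof}

Fix a finite nonempty set $Z$ of points, independent of the radii, and let $\Phi=f|Z|+\cost(X,Z)$.
We write $a^+=\max\{a,0\}$.

\begin{theorem}\label{thmNumber}
The centers of Algorithm~\ref{algKnown} satisfy
\[
\E\Big[\big(\max_t|S_t|-|Z|\big)^+\Big]\le2^z\cost(X,Z)/f .
\]
In particular, $\E[\max_t|S_t|]\le2^z\Phi/f$.
\end{theorem}
\begin{proof}
Call an item $y$ \emph{stray} if $\rho(y)<2d(y,Z)$.
This requires $u_y<2^zd(y,Z)^z/f$, which has probability at most $2^zw(y)d(y,Z)^z/f$.
If $y$ and $y'$ are not stray and have the same nearest point in $Z$, then $d(y,y')\le\max\{\rho(y),\rho(y')\}$.
By Lemma~\ref{lemBasic}(a) they are never centers at the same time.
So $|S_t|-|Z|$ never exceeds the number of stray items in $X$.
\end{proof}

The bound on $T_t$ needs two lemmas.
The first is a tail version of the waiting lemma of \cite{LSS14}.
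For a set $B$ of items and a power of two $\sigma$, let $N(B,\sigma)$ be the total weight of the items of $B$ that arrive strictly before every item of $B$ of radius at most $\sigma$.

\begin{lemma}\label{lemWait}
For fixed $B$, $\sigma$ and $a\ge0$, we have $\E[(N(B,\sigma)-a)^+]\le(f/\sigma^z)\exp(-a\sigma^z/f)$.
\end{lemma}
\begin{proof}
We have $\Pr[\rho(x)>\sigma]=\exp(-w(x)\sigma^z/f)$.
If $N(B,\sigma)>s$, then all radii in the shortest prefix of $B$ of weight more than $s$ exceed $\sigma$.
This has probability at most $\exp(-s\sigma^z/f)$.
Integrate over $s\ge a$.
\end{proof}

The second lemma replaces the decomposition into rings.
Build nested nets $Z_j$, $j\in\mathbb Z$, as follows.
For all sufficiently small $j$ let $Z_j=Z$.
In general, let $Z_j$ be a maximal subset of $Z_{j-1}$ whose pairwise distances exceed $2^j$.
Every point of $Z$ is within $2^j+2^{j-1}+\cdots=2^{j+1}$ of $Z_j$.
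A pair $(c,j)$ with $c\in Z_j$ is \emph{crowded} if another point of $Z_j$ lies within $2^{j+9}$ of $c$, and \emph{isolated} otherwise.

\begin{lemma}\label{lemCrowded}
There are at most $20|Z|$ crowded pairs.
\end{lemma}
\begin{proof}
Fix $j$.
If $(c,j)$ is crowded and $c\in Z_{j+10}$, choose another point $c'\in Z_j$ within $2^{j+9}$ of $c$.
Points of $Z_{j+10}$ are more than $2^{j+10}$ apart.
So $c'\notin Z_{j+10}$, and different points $c$ choose different points $c'$.
Hence there are at most $2|Z_j\setminus Z_{j+10}|$ crowded pairs with index $j$.
Each point of $Z$ lies in $Z_j\setminus Z_{j+10}$ for at most ten values of $j$.
\end{proof}

\begin{theorem}\label{thmCost}
Algorithm~\ref{algKnown} satisfies $\E[\max_tT_t]=O(\Phi)$.
Moreover, for every fixed $t$,
\begin{equation}\label{eqReach}
\E\Big[\sum_xw(x)b_t(x)^z\Big]=O(\Phi).
\end{equation}
\end{theorem}
\begin{proof}
Throughout the proof, $\lambda$ stands for $2^j$.
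For $c\in Z_j$, let $B_{c,j}$ be the set of items of $X$ within $3\lambda$ of $c$.
Fix a time $t$ and an item $x$ whose center $y=\pi_t(x)$ is at positive distance from it.
Choose $j$ so that
\[
64\lambda\le d(x,y)<128\lambda .
\]
If $d(x,Z)>\lambda$, then $d(x,y)<128\,d(x,Z)$.
Such items contribute at most $128^z\cost(X,Z)$ to $T_t$.
Otherwise $x\in B_{c,j}$ for some $c\in Z_j$.
If an item of $B_{c,j}$ of radius at most $\lambda$ arrived no later than $x$, Lemma~\ref{lemBasic}(d) would give $d(x,y)\le45\lambda$.
Therefore $x$ is counted in $N(B_{c,j},\lambda)$.

\emph{Crowded pairs.}
The items for which $(c,j)$ is crowded contribute at most $128^zG_1$, where
\[
G_1=\sum_{(c,j)\text{ crowded}}\lambda^zN(B_{c,j},\lambda).
\]
Lemma~\ref{lemWait} with $a=0$ and Lemma~\ref{lemCrowded} give $\E[G_1]\le20f|Z|$.

\emph{Isolated pairs.}
There are too many isolated pairs to pay $f$ for each, so we charge the center $y$ instead.
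Call $(y,c,j)$ a \emph{triple} if $y$ is an item, $(c,j)$ is isolated, and $61\lambda\le d(y,c)<131\lambda$.
This definition does not involve the radii, and every remaining item $x$ gives rise to a triple with $y\in S_t$.
In a triple, all other points of $Z_j$ are more than $381\lambda$ away from $y$.
So $c$ is the unique nearest point of $Z_j$ to $y$, and
\[
59\lambda\le d(y,Z)<131\lambda .
\]
It follows that each item $y$ belongs to at most two triples.

For a triple, put $\sigma=\max\{\lambda,\rho(y)/256\}$.
We claim that every $x$ that gives rise to it is counted in $N(B_{c,j},\sigma)$.
We have shown this when $\sigma=\lambda$.
If $\sigma>\lambda$, no item of $B_{c,j}$ of radius at most $\sigma$ has arrived by time $t$, since Lemma~\ref{lemBasic}(c) would then give $256\sigma=\rho(y)\le134\lambda+3\sigma$.
This proves the claim.
The remaining items therefore contribute at most $128^z(2f|S_t|+G_2)$, where
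\[
G_2=\sum_{\text{all triples }(y,c,j)}\big(\lambda^zN(B_{c,j},\sigma)-f\big)^+ .
\]
Consider one term and condition on $u_y$.
This fixes $\sigma$ and does not affect the radii in $B_{c,j}$, because $y\notin B_{c,j}$.
By Lemma~\ref{lemWait} with $a=f/\lambda^z$, the conditional expectation of the term is at most
\[
f(\lambda/\sigma)^z\exp\big(-(\sigma/\lambda)^z\big)\le f\exp\big(-fu_y/(256\lambda)^z\big).
\]
The density of $u_y$ is at most $w(y)$.
Integrating over $u_y$ bounds the expectation of the term by $w(y)(256\lambda)^z\le5^zw(y)d(y,Z)^z$.
Thus $\E[G_2]\le2\cdot5^z\cost(X,Z)$.

Altogether,
\[
T_t\le128^z\big(\cost(X,Z)+G_1+G_2+2f|S_t|\big).
\]
Neither $G_1$ nor $G_2$ depends on $t$, so Theorem~\ref{thmNumber} gives the first statement.

For (\ref{eqReach}), partition the first $t$ items by their nearest point in $Z$.
In a nonempty part $P$, let $q$ be the item with the smallest $u_q$.
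Then $q$ is distributed in proportion to weight, and $u_q$ is exponential of rate $w(P)$.
Hence
\[
\E\Big[\sum_{x\in P}w(x)d(x,q)^z\Big]\le2^z\cost(P,Z),\qquad\E[w(P)\rho(q)^z]\le2^zf .
\]
Lemma~\ref{lemBasic}(c) gives $b_t(x)\le3d(x,\pi_t(x))+2d(x,q)+6\rho(q)$.
Raise this to the power $z$ and sum over the items.
\end{proof}

\section{Fully Streaming Algorithm}\label{secStream}

We now drop the assumption that $f$ is known.
Algorithm~\ref{algStream} starts from a value that is certainly small enough, and multiplies it by a large constant $\beta=\beta(z)$ whenever it holds more than $K=2k$ centers.
A stream with at most $k$ distinct points is stored exactly, so we assume that there are more.
Among any $k+1$ points, two share an optimal center.
Hence the value $w^*$ below satisfies $0<w^*\le W^*$.

\begin{algorithm}[h]
\begin{algorithmic}
\STATE {\bf input:} $V$, $k$
\STATE read $V$ until $k+1$ distinct points have appeared; $S\gets$ these points, weighted by multiplicity
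\STATE $w^*\gets\min_{y\ne y'\in S}(d(y,y')/2)^z$; \ $f_1\gets w^*/k$
\FOR{phases $r=1,2,\dots$}
\STATE let $X_r$ be the weighted points of $S$, followed by all unread points of $V$ with weight $1$
\STATE run Algorithm~\ref{algKnown} on $X_r$ with cost $f_r$ and fresh radii, until it holds $K+1$ centers or $X_r$ ends
\STATE $S\gets$ its centers, with weights $\mu$
\STATE {\bf if} $|S|\le K$ {\bf then return} $S$; {\bf else} $f_{r+1}\gets\beta f_r$
\ENDFOR
\end{algorithmic}
\caption{Streaming summary in $O(k)$ words}\label{algStream}
\end{algorithm}

A phase cannot overflow before it has read $K+1$ items, so it always reads all the centers of the previous phase.
The memory is therefore $O(k)$ words.
To bound the error made in a phase, we first show that having few centers certifies a small optimal cost.

\begin{lemma}\label{lemCertify}
If $\opt_K(X)>0$, then Algorithm~\ref{algKnown} ends with at most $K$ centers with probability at most $12^z(K+1)f/\opt_K(X)$.
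\end{lemma}
\begin{proof}
For the analysis only, scan the items by increasing $u_x$ and build a set $J$.
Add $x$ to $J$ if, at that moment, $|J|\le K$ and $d(x,J)^z>12^zfu_x$, where $d(x,\emptyset)=\infty$.
If $x$ is added after $x'$, then $d(x,x')>6\rho(x)\ge3\rho(x)+3\rho(x')$.
By Lemma~\ref{lemBasic}(b), the two items have different final centers.
So it suffices to bound the probability that the final $J$ has at most $K$ elements.

Fix $x$ and all values other than $u_x$, and perform the scan without $x$.
The values of $u_x$ for which $x$ would be added form an interval from $0$ to some $\theta_x\in[0,\infty]$.
Let $e_x=\min\{u_x,\theta_x\}$.
Given the other values,
\[
\Pr[x\in J]=1-e^{-w(x)\theta_x}=w(x)\,\E[e_x].
\]
Summing over $x$ gives $\E[\sum_xw(x)e_x]=\E[|J|]\le K+1$.

Suppose that the final $J$ has at most $K$ elements and $x\notin J$.
Then the scans with and without $x$ coincide, and $e_x=\theta_x\ge d(x,J)^z/(12^zf)$.
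Hence $\sum_xw(x)e_x\ge\cost(X,J)/(12^zf)\ge\opt_K(X)/(12^zf)$.
Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lemPhase}
Let $\tau$ be the first time at which Algorithm~\ref{algKnown} holds $K+1$ centers, or the length of $X$ if there is none.
For every $X$ and every $s\ge1$, $\Pr[T_\tau>sKf]=O(s^{-1/2})$.
\end{lemma}
\begin{proof}
Let $t_1$ be the length of the shortest prefix of $X$ with $\opt_K>\sqrt s\,Kf$, or the length of $X$ if there is none.
By Lemma~\ref{lemCertify}, $\Pr[\tau>t_1]=O(s^{-1/2})$.
Let $Z$ consist of item number $t_1$ and an optimal set of $K$ centers for the items before it.
For the first $t_1$ items we then have $\Phi=O(\sqrt s\,Kf)$.
Theorem~\ref{thmCost} and Markov's inequality give $\Pr[\max_{t\le t_1}T_t>sKf]=O(s^{-1/2})$.
\end{proof}

If $X'$ arises from $X$ by moving each item $x$ to a point $\varphi(x)$, we call $M=\sum_xw(x)d(x,\varphi(x))^z$ the \emph{price} of the move.
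For every $C$,
\begin{equation}\label{eqMove}
\cost(X',C)\le2^z(\cost(X,C)+M),\qquad\cost(X,C)\le2^z(\cost(X',C)+M).
\end{equation}
Let $R$ be the last phase, let $T^{(r)}$ be the value of $T_\tau$ in phase $r$, and put
\[
M_r=\Big(\sum_{i\le r}\big(T^{(i)}\big)^{1/z}\Big)^z .
\]
By Minkowski's inequality, $X_r$ arises from $V$ at price at most $M_{r-1}$.
Likewise, the final weighted set $S$ arises from $V$, and from each $X_r$, at price at most $M_R$.

\begin{theorem}\label{thmStream}
With probability at least $0.99$, Algorithm~\ref{algStream} satisfies
\[
kf_R=O(W^*)\qquad\text{and}\qquad M_r=O\big(\sqrt{kf_rW^*}\big)\quad\text{for all }r\le R .
\]
In particular, $M_R=O(W^*)$.
The same holds, with the same constants, for any smaller deterministic choice of $f_1>0$.
\end{theorem}
\begin{proof}
We will choose constants $s\ge1$ and $\beta\ge16^z$, in this order.
Until they are chosen, $O(\cdot)$ does not depend on them.
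Let $r^*$ be the first index with $kf_{r^*}\ge\beta W^*$, and write $f^*=f_{r^*}$.
Since $kf_1\le W^*$, we have $r^*\ge2$ and $kf^*\le\beta^2W^*$.

Call a phase $r\le r^*$ \emph{bad} if it is executed and $T^{(r)}>sK\sqrt{f_rf^*}$.
Given the earlier phases, $X_r$ is fixed.
By Lemma~\ref{lemPhase}, phase $r$ is bad with probability $O(s^{-1/2}\beta^{-(r^*-r)/4})$.
These bounds sum to $O(s^{-1/2})$, and we choose $s$ to make the sum at most $1/200$.
If no phase up to $r\le r^*$ is bad, summing a geometric series gives
\begin{equation}\label{eqM}
M_r\le2^zsK\sqrt{f_rf^*}.
\end{equation}

Condition on a history that reaches phase $r^*$ with no earlier bad phase, and let $C^*$ be optimal for $V$.
By (\ref{eqMove}) and (\ref{eqM}),
\[
\cost(X_{r^*},C^*)\le2^z(W^*+M_{r^*-1})=O\big(skf^*/\sqrt\beta\big).
\]
An overflow in phase $r^*$ requires $|S_t|-|C^*|\ge k+1$ for some $t$.
By Theorem~\ref{thmNumber}, this has probability $O(s/\sqrt\beta)$.
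We choose $\beta$ to make it at most $1/200$.
With probability at least $0.99$, then, $R\le r^*$ and (\ref{eqM}) holds for all $r\le R$.
\end{proof}

\begin{theorem}\label{thmConstant}
There is a one-pass algorithm that uses $O(k)$ words and, with probability at least $0.99$, returns in polynomial time at most $k$ centers of cost $O(W^*)$.
\end{theorem}
\begin{proof}
Run Algorithm~\ref{algStream}.
Single-swap local search finds, in polynomial time and $O(k)$ words, a constant-factor approximation $C'$ to the best choice of $k$ centers from $S$ for the weighted set $S$ \cite{AGKMMP04,GT08}.
Restricting the centers to $S$ loses at most a factor $2^z$, since each center can be replaced by its nearest point of $S$.
On the event of Theorem~\ref{thmStream}, (\ref{eqMove}) gives first $\cost(S,C')=O(W^*)$ and then $\cost(V,C')=O(W^*)$.
The pass takes $O(nk+k^2R)$ operations, and $R=O(1+\log(W^*/w^*))$ on the same event.
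\end{proof}

\section{Algorithm with the Optimal Approximation Factor}\label{secOptimal}

To reach the factor $2^z+\eps$ we keep a set $F$ of candidate centers and a weighted set $Y$ on which solutions are evaluated.
For fixed $\eps$ the set $F$ has $O(k)$ points, so it has only $2^{O(k)}$ subsets.
The set $Y$ has to be accurate only for these, which is how it avoids the lower bound for coresets.

From here on, $\eps$ is smaller than a suitable constant.
We use the standard inequality
\begin{equation}\label{eqEps}
\big|d(x,C)^z-d(y,C)^z\big|=O\big(\eps\,d(y,C)^z+\eps^{1-z}d(x,y)^z\big).
\end{equation}
To see it, bound the left side by $z\,d(x,y)(d(y,C)+d(x,y))^{z-1}$ and distinguish whether $d(x,y)\le\eps\,d(y,C)$.

\subsection{A known facility cost}

Algorithm~\ref{algSample} runs two independent copies of Algorithm~\ref{algKnown}.
The \emph{auxiliary} copy supplies $F$.
The \emph{main} copy, to which $S_t,\pi_t,\mu_t,b_t,T_t$ refer, supplies weighted centers whose error is corrected by a sample $Q$.
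Let $m=\eps^{-z-2}$.
The sampling probability of an item $x$ at time $t$ is
\[
p_t(x)=\min\left\{1,\ m\,w(x)\left(\frac{b_t(x)^z}{f}+\frac1{\mu_t(\pi_t(x))}\right)\right\}.
\]
It is nonincreasing in $t$, by Lemma~\ref{lemBasic}(b) and because clusters only grow and merge.

In a long stream the sample may be too large at some moments.
We never evict an item for this reason.
Instead, an item that arrives while $Q$ is full is \emph{skipped}, and is later represented by a substitute $\varphi(x)$.
The map $\varphi$ will come from an independent run of Algorithm~\ref{algStream}.

\begin{algorithm}[h]
\begin{algorithmic}
\STATE {\bf input:} $X$, $k$, $f$, $\eps$
\STATE start the main copy with cost $f$ and the auxiliary copy with cost $\eps^{z+1}f$
\STATE $Q\gets\emptyset$; \ $H\gets mk\eps^{-z}$; \ $\kappa\gets(1+100\cdot2^z)k$
\FOR{$x\in X$, arriving at time $t$}
\STATE feed $x$ to both copies
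\STATE {\bf abort} if the main copy has more than $\kappa$ centers or the auxiliary copy has more than $\kappa\eps^{-z-1}$
\STATE draw $\xi_x$ uniformly from $[0,1]$
\STATE {\bf if} $|Q|\ge H$ {\bf then} report $x$ as skipped; {\bf else} add $x$ to $Q$
\STATE delete from $Q$ every $x'$ with $\xi_{x'}>p_t(x')$
\ENDFOR
\STATE $F\gets$ the centers of the auxiliary copy
\end{algorithmic}
\caption{Candidates and a correcting sample}\label{algSample}
\end{algorithm}

Each $x\in Q$ is stored with $w(x)$, $\xi_x$ and a pointer to its current center.
Each center $y$ of the main copy has one more counter $a(y)$, the weight of its items that were not skipped.
The memory is $O(k\eps^{-2z-2})$ words.

We omit the subscript $t$ at the end of the stream.
For $y\in S$, let
\[
\hat a(y)=\sum_{x\in Q,\ \pi(x)=y}w(x)/p(x),
\]
and call $y$ \emph{balanced} if $\hat a(y)\le a(y)+\eps\mu(y)$.
Let $Q'$ be the set of items of $Q$ whose center is balanced.
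The set $Y$ consists of the following points, all with nonnegative weights:
\begin{itemize}
\item each $x\in Q'$, with weight $w(x)/p(x)$;
\item each $y\in S$, with weight $a(y)+\eps\mu(y)$, reduced by $\hat a(y)$ if $y$ is balanced;
\item the point $\varphi(x)$ with weight $w(x)$, for each skipped $x$.
\end{itemize}

\begin{theorem}\label{thmSample}
Fix $X$, a map $\varphi$ of price at most $kf$, and nonempty sets $Z,C_0$ of at most $k$ points each, with $\cost(X,Z)\le kf$.
With probability at least $0.93$, Algorithm~\ref{algSample} does not abort and the following hold.
\begin{enumerate}
\item[(i)] Some $C\subseteq F$ with $|C|\le k$ has $\cost(X,C)\le2^z\cost(X,Z)+O(\eps kf)$.
\item[(ii)] For $C=C_0$ and for every $C\subseteq F$ with $1\le|C|\le k$,
\[
|\cost(Y,C)-\cost(X,C)|=O(\eps)\,(\cost(X,C)+kf).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
We analyze the process with the abort rule switched off.
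By Theorem~\ref{thmNumber}, the rule would apply with probability at most $0.02$.
We will exclude five more events, each of probability at most $0.01$.

\emph{Candidates.}
Let $P_i$ be a nonempty cluster of $X$ with respect to $Z$, and let $c_i\in Z$ be its center.
Let $P_i'$ consist of the items $q\in P_i$ with $d(q,c_i)^z\le(1+\eps)\cost(P_i,Z)/w(P_i)$.
By Markov's inequality, $w(P_i')\ge\eps w(P_i)/2$.
Let $q_i\in P_i'$ have the smallest value of $u$ in the auxiliary copy.
Its radius in that copy satisfies
\[
\E[w(P_i)\rho(q_i)^z]\le2^z\eps^{z+1}f\,w(P_i)/w(P_i')\le2^{z+1}\eps^zf .
\]
So $\sum_iw(P_i)\rho(q_i)^z=O(\eps^zkf)$ with probability at least $0.99$.
By Lemma~\ref{lemBasic}(b), $F$ has a point within $3\rho(q_i)$ of each $q_i$.
For the set $C$ of these points, Minkowski's inequality gives
\[
\cost(X,C)^{1/z}\le(2+\eps)\cost(X,Z)^{1/z}+O(\eps)(kf)^{1/z}.
\]
This implies (i).

\emph{Skipped items.}
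Here $\Phi\le2kf$.
By (\ref{eqReach}) and Theorem~\ref{thmNumber}, the expected size of $Q$ after any fixed step $t$ is at most
\[
\E\Big[\sum_xp_t(x)\Big]\le m\,\E\Big[\frac1f\sum_xw(x)b_t(x)^z+|S_t|\Big]=O(mk).
\]
Thus each item is skipped with probability $O(mk/H)=O(\eps^z)$.
Since $\varphi$ is fixed, the first of the following bounds holds with probability at least $0.99$.
By Theorem~\ref{thmCost}, so does the second.
\begin{equation}\label{eqSkip}
\sum_{x\text{ skipped}}w(x)d(x,\varphi(x))^z=O(\eps^zkf),\qquad T=O(kf).
\end{equation}

\emph{Unbalanced centers.}
From now on condition on the values $u$ in both copies.
This fixes $F,S,\pi,\mu,T$ and all the $p_t$.
As $p_t$ is nonincreasing, $x$ is in the final $Q$ exactly when it was not skipped and $\xi_x\le p(x)$.
Define
\[
\eta_x=\mathbf 1[x\text{ not skipped}]\cdot w(x)\left(\frac{\mathbf 1[\xi_x\le p(x)]}{p(x)}-1\right).
\]
Whether $x$ is skipped depends only on the values $\xi$ of earlier items.
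So the $\eta_x$ are martingale differences in order of arrival.
If $p(x)=1$, then $\eta_x=0$.
Otherwise $|\eta_x|\le w(x)/p(x)$, the conditional variance of $\eta_x$ is at most $w(x)^2/p(x)$, and with $D_x=d(x,\pi(x))$ we have
\begin{equation}\label{eqRatio}
\frac{w(x)}{p(x)}\le\frac{\mu(\pi(x))}m,\qquad\frac{w(x)}{p(x)}D_x^z\le\frac fm .
\end{equation}

Fix $x$, let $y=\pi(x)$, and condition further on $\xi_x\le p(x)$.
We have $\hat a(y)-a(y)=\sum_{\pi(x')=y}\eta_{x'}$.
The term of $x$ is at most $\mu(y)/m\le\eps\mu(y)/2$.
The other terms are still martingale differences, because the values $\xi$ are independent.
By (\ref{eqRatio}) their sum has variance at most $\mu(y)^2/m$.
By Chebyshev's inequality, $y$ is unbalanced with conditional probability at most $4/(m\eps^2)=4\eps^z$.
Therefore
\[
U=\sum_{x\in Q\setminus Q'}\frac{w(x)}{p(x)}D_x^z
\]
has expectation at most $4\eps^zT$, and $U\le400\eps^zT$ with probability at least $0.99$.

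\emph{The error for one solution.}
Fix $C$, and put $\Gamma=\cost(X,C)+kf$ and $\Delta_x=d(x,C)^z-d(\pi(x),C)^z$.
Give $S$ the weights $\mu$.
When $T=O(kf)$, (\ref{eqMove}) gives $\cost(S,C)=O(\Gamma)$.
By the definition of $Y$,
\begin{align*}
\cost(Y,C)-\cost(X,C)={}&\eps\cost(S,C)+\sum_{x\text{ skipped}}w(x)\big(d(\varphi(x),C)^z-d(x,C)^z\big)\\
&+\sum_{x\in Q'}\frac{w(x)}{p(x)}\Delta_x-\sum_{x\text{ not skipped}}w(x)\Delta_x .
\end{align*}
The first line of the right side is $O(\eps\Gamma)$ in absolute value, by (\ref{eqEps}) and (\ref{eqSkip}).
In the second line, call $x$ \emph{far} if $D_x\le\eps\,d(\pi(x),C)$, and \emph{near} otherwise.

For a far item, (\ref{eqEps}) gives $|\Delta_x|=O(\eps)\,d(\pi(x),C)^z$.
Since $Q'$ meets only balanced clusters, the coefficients of the items of any center $y$ have absolute values summing to at most $3\mu(y)$.
So far items contribute $O(\eps)\cost(S,C)=O(\eps\Gamma)$.

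For a near item, (\ref{eqEps}) gives $|\Delta_x|=O(\eps^{1-z})D_x^z$.
Near items therefore contribute $\sum_{x\text{ near}}\eta_x\Delta_x$, up to an error of $O(\eps^{1-z}U)=O(\eps kf)$.
By (\ref{eqRatio}), the terms of this martingale are bounded in absolute value by some $\Lambda=O(\eps^{1-z}f/m)=O(\eps^3f)$.
Their conditional variances sum to at most
\[
\nu=\Lambda\sum_xw(x)|\Delta_x|\le\Lambda\big(\cost(X,C)+\cost(S,C)\big)=O(\Lambda\Gamma).
\]
Freedman's inequality \cite{Freedman75} states that such a sum exceeds $h$ in absolute value with probability at most $2\exp(-h^2/(2\nu+2\Lambda h))$.
Take $h=c\,\eps\Gamma$ for a large constant $c$.
Since $\Gamma\ge kf$, the probability is at most $2e^{-k/\eps}$.

\emph{All solutions.}
The last event is the only one that depends on $C$.
If $|F|\le\kappa\eps^{-z-1}$, then (ii) concerns $\exp(O(k\log(1/\eps)))$ sets $C$, all fixed by the conditioning.
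For small $\eps$, the union bound over them is at most $0.01$.
\end{proof}

\subsection{An unknown facility cost}

Let $L=\lceil2z\log_\beta(1/\eps)\rceil$.
The full algorithm runs Algorithm~\ref{algStream} with $f_1=w^*/(k\beta^L)$.
We call this the \emph{base run}, and $S,R,X_r,M_r$ now refer to it.
For every $r\ge1$ put $f_r=\beta^{r-1}f_1$ and $g_r=\beta^Lf_r$.

When phase $r$ begins, we start \emph{instance} $r$ of Algorithm~\ref{algSample}, with facility cost $g_r$ and independent random choices.
Its input is the whole sequence $X_r$, so it keeps reading the points of $V$ during later phases.
It is discarded when phase $r+L+1$ begins.

For instance $r$, the substitute $\varphi(x)$ is the center of the base run that holds the weight of $x$ at the end.
To maintain the skipped weights, each center of the base run has one extra counter per live instance.
An item of $X_r$ is shown to instance $r$ before the base run processes it.
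If it is skipped, its weight is also entered in the extra counter for $r$.
These counters are added up in merges and carried between phases, like the weights.
They do not influence the base run.

At the end, compute $C'$ as in Theorem~\ref{thmConstant}, deterministically from $S$, and let $\hat W=kf_R+\cost(S,C')$.
Let $r$ be the least index with $kg_r\ge c_0\hat W$, for a constant $c_0\ge1$ fixed below.
Then $g_r\ge f_R$, so $r\ge R-L$.
If $r\le R$, take $F$ and $Y$ from instance $r$.
If $r>R$, or if that instance aborted, take $F=Y=S$.
Return the set of at most $k$ points of $F$ that minimizes $\cost(Y,\cdot)$.

\begin{theorem}\label{thmMain}
For all $\eps,\delta\in(0,1/2)$ there is a one-pass algorithm that uses
\[
O\big(k\,\eps^{-2z-2}\log(1/\eps)\log(1/\delta)\big)
\]
words and, with probability at least $1-\delta$, returns at most $k$ input points of cost at most $(2^z+\eps)W^*$.
\end{theorem}
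\begin{proof}
At most $L+1$ instances are live at a time, so the algorithm above uses $O(k\eps^{-2z-2}\log(1/\eps))$ words.
Condition on a base run for which the conclusion of Theorem~\ref{thmStream} holds.
Then $\hat W=O(W^*)$.
Also, by (\ref{eqMove}),
\[
W^*\le\cost(V,C')\le2^z(\hat W+M_R)=O\big(\hat W+\sqrt{\hat WW^*}\big),
\]
and so $W^*=O(\hat W)$.
We can therefore fix $c_0$ so that $c_0\hat W\ge2^z(W^*+M_R)$ in every such run.
Since $kg_1=w^*<c_0\hat W$, the chosen index satisfies $kg_r\le\beta c_0\hat W=O(W^*)$.
Hence $kf_r=O(\eps^{2z}W^*)$, and Theorem~\ref{thmStream} gives
\begin{equation}\label{eqPrefix}
M_i=O(\eps^zW^*)\qquad\text{for all }i\le\min\{r,R\}.
\end{equation}

Fix any nonempty set $C_0$ of at most $k$ points.
We claim that with probability at least $0.93$:
\begin{enumerate}
\item[(A)] $F$ contains a solution whose cost on $V$ is at most $(2^z+O(\eps))W^*$;
\item[(B)] $\cost(Y,C)=(1\pm O(\eps))\cost(V,C)$ for $C=C_0$ and for every solution $C\subseteq F$.
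\end{enumerate}
Recall that every solution has $\cost(V,C)\ge W^*$.

If $r>R$, then $S$ arises from $V$ at price $O(\eps^zW^*)$ by (\ref{eqPrefix}).
By (\ref{eqEps}), the estimate in (B) holds for all solutions.
Replacing each optimal center by its nearest point of $S$ then gives (A).

If $r\le R$, the same argument gives $\cost(X_r,C)=(1\pm O(\eps))\cost(V,C)$ for all solutions.
The conditioning fixes $r$, $X_r$ and $\varphi$, and leaves the random choices of instance $r$ untouched.
The price of $\varphi$ is at most $M_R\le kg_r$.
An optimal solution $C^*$ for $V$ has $\cost(X_r,C^*)\le2^z(W^*+M_R)\le kg_r$.
So Theorem~\ref{thmSample} applies with $Z=C^*$ and $f=g_r$.
As $kg_r=O(W^*)$, it yields (A) and (B).

Without the conditioning, (A) and (B) hold with probability at least $0.9$.
They imply that the returned set costs at most $(2^z+O(\eps))W^*$.

For general $\delta$, make $\ell=\Theta(\log(1/\delta))$ independent runs in parallel, with outputs $C_i$ and weighted sets $Y_i$.
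Score $C_i$ by the median of $\cost(Y_j,C_i)$ over $j\ne i$, and return the output of lowest score.
Given $C_i$, these estimates are independent, and each is accurate with probability at least $0.9$ by (B) with $C_0=C_i$.
By the Chernoff bound, with probability $1-\ell e^{-\Omega(\ell)}\ge1-\delta$ all scores are within a factor $1\pm O(\eps)$ of the true costs and some run succeeds.
Rescaling $\eps$ by a constant finishes the proof.
\end{proof}

The final minimization is the only step that takes exponential time.
By (A) and (B), replacing it by an $\alpha$-approximation for weighted clients $Y$ and facilities $F$ gives the factor $(2^z+\eps)\alpha$.
For $k$-median, multi-swap local search has $\alpha=3+\eps$ \cite{AGKMMP04} and needs only linear workspace.
For every fixed $\eps$ this gives a $(6+\eps)$-approximation in polynomial time and $O(k)$ words.

\end{document}
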